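\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Dl}{\mathcal{D}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Pl}{\mathcal{P}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newenvironment{demo}{\par\noindent{\it Proof.--} }{\hfill$\square$\par\medskip}

\begin{document}
\title{A sharp lower bound for the number of periodic geodesics on contact
sub-Riemannian 3D manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This paper counts the periodic geodesics of an arbitrary sub-Riemannian metric on a
closed contact 3D manifold. Colin de Verdi\`ere \cite{CdV-22} proved that a non
degenerate periodic Reeb orbit of period $T_0$ is a limit of periodic geodesics of
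lengths $l_k\sim2\sqrt{\pi kT_0}$. For generic metrics, this gives a lower bound of
order $L^2$ for the number of periodic geodesics of length at most $L$. We remove the
non degeneracy assumption and obtain a bound of order $L^2\log L$, with the optimal
constant.

Let $(M,D,g)$ be a closed connected contact sub-Riemannian 3D manifold, with canonical
contact form $\alpha$. A {\it family} is a connected component of the space of prime
periodic geodesics, taken up to translation and reversal of time. Let $N(L)$ be the
number of families containing a geodesic of length $\leq L$. Let $\Lambda(L)$ be the
number of distinct lengths $\leq L$ of prime periodic geodesics. Put
\[ T_*=\sup\{T_{\min}(h\alpha)\mid h\in C^\infty(M),\ 0<h\leq1\}, \]
where $T_{\min}$ is the smallest period of the Reeb flow. This number is finite (see
Section \ref{sec:setup}).

\begin{theo}\label{theo:count}
For every such $(M,D,g)$,
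\[ \liminf_{L\to\infty}\frac{N(L)}{L^2\log L}\geq\frac{3}{2\pi^3T_*},\qquad
   \liminf_{L\to\infty}\frac{\Lambda(L)}{L^2}\geq\frac1{4\pi T_*}. \]
For the standard sphere $S^3$, both limits exist and both inequalities are equalities.
\end{theo}

The geodesics that we count go $j$ times along a Reeb orbit and $k$ times around it.
The case $j=1$ gives the following extension of the existence statement of
\cite{CdV-22}.

\begin{theo}\label{theo:seq}
\begin{enumerate}
\item For every $T_1>T_*$ there are a number $T<T_1$, prime periodic geodesics
$\gamma_k$, $k\geq k_0$, and periodic Reeb orbits $\Gamma_k$ of period $T$, such that
the Hausdorff distance from $\gamma_k$ to $\Gamma_k$ tends to $0$ and $\gamma_k$ has
length $2\sqrt{\pi kT}+O(k^{-1/2})$.
\item If a Reeb orbit $\Gamma$ of period $T_0$ is an isolated fixed point of non zero
index of its Poincar\'e map, the same conclusion holds with $T=T_0$ and
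$\Gamma_k=\Gamma$.
\item The assumption on the index cannot be dropped. Every $(M,D)$ carries a metric
for which some periodic Reeb orbit has a neighbourhood containing no other periodic
Reeb orbit and no periodic geodesic.
\end{enumerate}
\end{theo}

We do not claim a full asymptotic expansion of the lengths in the degenerate case.
Sections \ref{sec:setup} to \ref{sec:end} contain the proofs of the lower bounds and of
the existence statements. The sphere and the counterexample are treated in Section
\ref{sec:ex}.

\section{Motivations}

Lerario and Mondino \cite{LM} proved that every compact contact sub-Riemannian manifold
has a periodic geodesic. Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT-21}
conjectured that, near a non degenerate Reeb orbit and for each fixed $j$, there are
periodic geodesics of lengths about $2\sqrt{\pi jkT_0}$. The paper \cite{CdV-22}, which
treats $j=1$, is the closest work to ours; see also the survey \cite{CdV-24}. The
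lengths on the sphere were computed in \cite{CMV,KV}. The corresponding counting problem
for Riemannian 2-spheres is studied in \cite{Al}.

Theorem \ref{theo:count} raises two difficulties. First, the orbits provided by Taubes'
theorem \cite{Ta} may be degenerate, and then they need not attract any geodesic.
Second, the optimal constant requires pairs $(j,k)$ with $j$ almost as large as $k$, so
that small divisors appear.

Several of our tools are borrowed. The normal form is a global version of those of
\cite{Me,CHT-18}, and we derive it by Kruskal's averaging argument \cite{Kr,BS}. In
place of the Poincar\'e--Birkhoff theorem used in \cite{CdV-22}, we use a variational
reduction in the spirit of \cite{We,Bo}. Our blocks are those of Gromoll and Meyer
\cite{GM}. The small divisors are counted by Yomdin's method of polynomial approximation
\cite{Yo}. The preparation of the contact form in Section \ref{sec:remove} is close to
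the normal form of \cite{AB}.

\section{The setup}\label{sec:setup}

All data are smooth. As in \cite{CdV-22}, $D$ is oriented, and $\alpha$ is determined by
the conditions that $\ker\alpha=D$ and that $d\alpha|_D$ is the area form of $g$. We
write $R$ for the Reeb field, $\phi_t$ for its flow, and $\xi_D$ for the projection of a
vector $\xi$ on $D$ along $R$.

The {\it period} of an orbit is its minimal period. Its {\it multipliers} are the
eigenvalues of the linearized Poincar\'e map. Their product is $1$, and the orbit is
{\it degenerate} if both equal $1$. The positive multiples of all the periods form the
{\it spectrum}. It is closed, and has measure zero by Sard's theorem.

We use the following result of Hutchings \cite[\S1.3]{Hu}, which relies on
Seiberg--Witten theory. To each contact form on a closed 3-manifold is attached a number
$c_1\in(0,\infty)$, which is a finite sum of periods. It satisfies
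$c_1(h\alpha)\leq c_1(\alpha)$ for $0<h\leq1$, and it equals $\pi$ for the form
$\frac12\sum(x_idy_i-y_idx_i)$ on the unit sphere. Hence
\begin{equation}\label{eq:Tstar}
T_{\min}(\alpha)\leq T_*\leq c_1(\alpha)<\infty .
\end{equation}

\subsection{The normal form}

Let $E\to M$ be the unit circle bundle of $D$. Let $Z$ generate the clockwise rotations,
with period $2\pi$, and let $\vartheta$ be a connection form, $\vartheta(Z)=1$. The
covectors $h\alpha+g(v,(\cdot)_D)$, with $(v,h)\in E\times\R$, form the energy shell
$\{g^\star=1\}$ of the co-metric.

Let $\lambda$ be the Liouville form on this shell. The geodesics are the projections of
the characteristics of $d\lambda$, and their length is $\int\lambda$. Periodic geodesics
converge when their initial covectors and their lengths converge.

For $h>0$ we put $\e=1/h$. A remainder $O(\e^\infty)$ is always understood with all its
derivatives. The following statement is proved in the Appendix.

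\begin{prop}\label{prop:nf}
After a change of variables on $E\times[0,\e_0)$ which is the identity on $\{\e=0\}$,
and up to an exact form,
\[ \lambda=\bar\lambda+O(\e^\infty),\qquad
   \bar\lambda=\frac{\alpha_\e}{\e}+\frac\e2\vartheta , \]
where $\alpha_\e=\alpha+O(\e^2)$ is a smooth family of $1$-forms on $M$.
\end{prop}

\subsection{Clusters}

A {\it cluster} is a non empty compact union $K$ of periodic Reeb orbits, with a
continuous function $f:K\to(0,\infty)$, such that:
\begin{itemize}
\item[(C1)] $f$ is the period, except possibly on one {\it exceptional} orbit
$\Gamma_0$. The multipliers of $\Gamma_0$ are primitive $q$-th roots of unity,
$q\geq2$, and on $\Gamma_0$ the function $f$ is $q$ times the period. If there is no
exceptional orbit, we put $q=1$.
\item[(C2)] For $w\in K$, the map $d\phi_{f(w)}$ is unipotent on $D_w$.
\item[(C3)] If $\phi_t(w)=w$ and $(w,t)$ is close to the graph of $f$, then $w\in K$.
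\end{itemize}

Let $\exp$ be the exponential map of a linear connection on $TM$ preserving $D$. Let
$\Delta_w$ be the image under $\exp_w$ of a small disc of $D_w$, with coordinate
$y\in D_w$. The radii of $\Delta_w$ are tangent to $D$.

By the implicit function theorem, $f$ extends smoothly to a small neighbourhood $U$ of
$K$ so that $\phi_{f(w)}(w)\in\Delta_w$. We write
\[ \phi_{f(w)}(w)=\exp_wa(w). \]
Then $K=\{a=0\}$. A {\it return} to $\Delta_w$ will always mean the return at a time
close to $f(w)$. Let $A(w)$ be the derivative at $y=0$ of the return map.

The Reeb arc from $w$ to $\exp_wa(w)$, followed by a radius, is a loop $\ell_w$, and
$\int_{\ell_w}\alpha=f(w)$. Only the radius contributes to the first variation of this
integral. Up to $O(|a|)$ and modulo $R$, the variation of the radius interpolates
linearly between $\xi_D$ and $A\xi_D$. Therefore
\begin{equation}\label{eq:df}
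df(\xi)=d\alpha\big(a,\tfrac12(1+A)\xi_D\big)+O(|a|^2|\xi|).
\end{equation}

\subsection{Blocks}

If $K\ne M$, a {\it block} is a compact connected surface with corners $W\subset U$,
transverse to $R$, with the following properties for some numbers $c_-<c_+$.
\begin{itemize}
\item We have $c_-\leq f\leq c_+$ on $W$. The critical set of $f|_W$ is $K\cap W$, and
it does not meet $\pa W$.
\item The boundary consists of the sets $\pa_\pm W=W\cap\{f=c_\pm\}$, which may be
empty, and of finitely many {\it sides}. These are arcs along which $f$ goes from $c_-$
to $c_+$ with non zero derivative.
\end{itemize}
The block is {\it essential} if $H_*(W,\pa_-W;\Z_2)\ne0$.

Let $W$ be essential. It has non empty boundary, since $d\alpha$ is an area form on it,
so the bundle $E|_W$ is trivial. We can therefore fix a non zero class in
$H_*(E|_W,E|_{\pa_-W};\Z_2)$. For a function $G$ on $E|_W$, let $c(G)$ be the infimum,
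over the relative cycles in this class, of the maximum of $G$ on the cycle. Then
$|c(G)-c(G')|\leq\sup|G-G'|$.

We regard $f$ as a function on $E|_W$. Every $G$ which is $C^1$-close to $f$ has a
pseudo-gradient tangent to the sides. The deformation lemma shows that $c_-<c(f)<c_+$,
and that $c(G)$ is a critical value of $G$. We call $T=c(f)$ the {\it level} of the
block. It belongs to $f(K)$.

If $K=M$, then $f$ is a constant $T$ by (\ref{eq:df}). In this case we call $W=M$ an
essential block of level $T$, and we put $c(G)=\min G$.

\section{The averaged flow}\label{sec:av}

In Sections \ref{sec:av} to \ref{sec:weights} we treat two cases together.
\begin{itemize}
\item[I.] $K$ is a non degenerate orbit of period $T$, $W$ is one of its points, and
$c(G)=\min G$. The discs and the returns are defined as above, with $f=T$ on $K$.
\item[II.] $K$ is a cluster and $W$ is an essential block of level $T$.
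\end{itemize}

\subsection{Poincar\'e maps}

Let $R_\e=R+O(\e^2)$ span the kernel of $d\alpha_\e+\frac12\e^2d\vartheta$ on $M$,
normalized by $(\alpha_\e-\e\pa_\e\alpha_\e)(R_\e)=1$. The kernel of $d\bar\lambda$ is
spanned by
\[ \bar X=R_\e+2\e^{-2}Z, \]
where $R_\e$ is lifted horizontally to $E$. The kernel of $d\lambda$ is spanned by a
field $X=\bar X+O(\e^\infty)$.

\begin{lemm}
If $U$ is small, the holonomy angle of $\vartheta$ along $\ell_w$ has a continuous
determination $\kappa:U\to\R$.
\end{lemm}
\begin{demo}
It is enough to lift the angle over $K$. In case I it is constant on $K$. In case II,
interpolate linearly between the two connections on $D$ along the orbits given by
$\vartheta$ and by $d\phi_t$. This shows that the holonomy, as an automorphism of
$D|_K$, is homotopic to $A$. Since $A$ is unipotent, $1+s(A-1)$ joins it to the
identity.
\end{demo}

If there is an exceptional orbit, we add a constant so that $\kappa|_{\Gamma_0}$ is $q$
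times a determination of the holonomy angle of $\Gamma_0$.

For $z\in E_w$, transport $z$ along the radius to $\exp_wy$ and rotate it by the angle
$\theta$. This gives a parametrization $\sigma_z(y,\theta,\e)$ of
$E|_{\Delta_w}\times(0,\e_0)$, with $\theta\in\R$. In these coordinates the return map
of $\bar X$ is
\[ \bar\Pl_w(y,\theta,\e)=\big(P_w(y,\e),\ \theta+2\e^{-2}\tau_w(y,\e),\ \e\big). \]
Here $P_w$ is the return map of $R_\e$. The function $\tau_w$ is the return time plus
$\e^2/2$ times the holonomy angle, determined by continuity from $\kappa$.

Both are smooth for $w\in U$, $|y|\leq r_0$, $0\leq\e<\e_0$. They differ by $O(\e^2)$
from the return map and the return time of $R$. We take $U$ and $r_0$ so small that the
fixed points of $P_w(\cdot,0)$ lie on $K$. Since $P_w$ preserves a smooth area form,
\begin{equation}\label{eq:det}
\det\pa_yP_w(y,\e)=1+O(|P_w(y,\e)-y|).
\end{equation}

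For bounded times, the derivatives of the flow of $\bar X$ are bounded by powers of
$1/\e$. By variation of constants, as in \cite[Appendix C]{CdV-22}, the return map of
$X$ is
\begin{equation}\label{eq:flat}
\Pl_z=\bar\Pl_w+O(\e^\infty),
\end{equation}
derivatives in $z$ included. The remainder is $2\pi$-periodic in $\theta$.

\subsection{Resonances}

A fixed point $y$ of $P_w(\cdot,\e)$ has a {\it rotation number}
$\tau_w(y,\e)/(\pi\e^2)$ and a {\it trace} ${\rm tr}\,\pa_yP_w(y,\e)$. These numbers
depend on the corresponding closed orbit of $R_\e$, and not on the disc used.

Fix an integer $m\geq1$ and put $n=12m+2$. Constants may depend on $m$. For a pair
$(j,k)$ of positive integers, we write $\nu=k/j$. The pair is {\it resonant} if there
are an integer $0<p<j$ and a fixed point whose rotation number and trace are within
$\nu^{-n}$ of $\nu$ and of $2\cos(2\pi p/j)$ respectively. A pair $(1,k)$ is never
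resonant.

We will call {\it Newton's lemma} the following form of the inverse function theorem.
Let $\Phi$ be a planar map with bounded $C^2$ norm, and let $d=|\det\Phi'(y)|>0$. Then
$\Phi$ is a diffeomorphism on the ball $B(y,cd)$, its inverse is $C/d$-Lipschitz, and
its image contains $B(\Phi(y),c'd^2)$.

\section{Summary of the proof}

The proof has four steps.
\begin{enumerate}
\item Each non resonant pair with $\nu$ large and $j\leq\nu^m$ gives an isolated set of
periodic geodesics (Section \ref{sec:broken}).
\item Resonant pairs are rare (Section \ref{sec:res}). So each non degenerate orbit and
each essential block contributes an explicit multiple of $L^2\log L$ to $N(L)$ (Section
\ref{sec:weights}).
\item An orbit whose multipliers are roots of unity loses a fixed proportion of the
pairs. An essential block around one of its iterates makes up for the loss (Section
\ref{sec:blocks}).
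\item If all orbits of period less than $T_1$ are degenerate and no block is essential,
a small change of the contact form removes them all. This is impossible for $T_1>T_*$
(Section \ref{sec:remove}).
\end{enumerate}

\section{Broken geodesics}\label{sec:broken}

\begin{prop}\label{prop:exist}
There is $\nu_0$ such that each non resonant pair with $\nu\geq\nu_0$ and $j\leq\nu^m$
determines a compact open subset $\Cl_{j,k}$ of the space of periodic geodesics, with
the following properties.
\begin{enumerate}
\item The sets $\Cl_{j,k}$ are disjoint. They consist of prime geodesics if $k$ is prime
to $j$ (case I) or to $qj$ (case II).
\item The set $\Cl_{j,k}$ contains a geodesic whose length $l$ satisfies
\[ l^2=4\pi jk\,\big(T(\nu)+O(\nu^{-\infty})\big), \]
where $T(\nu)=T+O(\nu^{-1})$ and $T(\nu+1)-T(\nu)=O(\nu^{-2})$. Its Hausdorff distance
to some orbit of $K\cap\{f=T\}$ tends to $0$ as $\nu\to\infty$.
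\end{enumerate}
\end{prop}

\begin{demo}
We treat case II first.

{\it The equations.} Fix $w\in W$ and $z\in E_w$. The unknowns are a sequence
$(y_i,\psi_i,\e_i)$, $i\in\Z/j\Z$, with $\sum y_i=0$ and $\sum\psi_i=0$, and a {\it
jump} $(b,e)\in D_w\times\R$. With $\theta_i=2\pi\nu i+\psi_i$, we require
\begin{equation}\label{eq:shoot}
\Pl_z(y_i,\theta_i,\e_i)=(y_{i+1}+b,\ \theta_{i+1},\ \e_{i+1}+e)\quad\text{for all }i .
\end{equation}
This makes sense because $j\nu$ is an integer. A solution defines a closed curve
$\gamma_z$, made of $j$ arcs of $X$ and of $j$ segments which are straight in the
coordinates $\sigma_z$. We put $F(z)=\int_{\gamma_z}\lambda$.

{\it The averaged solution.} Let $\e_\nu(w)$ solve $\tau_w(0,\e)=\pi\nu\e^2$. The
function $\sqrt\nu\,\e_\nu$ is smooth in $(w,\nu^{-1/2})$ and equals
$\sqrt{f/\pi}+O(\nu^{-1})$. Put
\[ \bar a=P_w(0,\e_\nu)=a+O(\nu^{-1}),\qquad \bar A=\pa_yP_w(0,\e_\nu). \]
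With $\bar\Pl_w$ in place of $\Pl_z$, the equations (\ref{eq:shoot}) have the solution
$y_i=0$, $\psi_i=0$, $\e_i=\e_\nu$, $(b,e)=(\bar a,0)$. The integral of $\bar\lambda$ on
the corresponding curve is $\bar F=j\e_\nu^{-1}(2f+O(\e_\nu^2))$. Hence
\begin{equation}\label{eq:G}
\bar G_\nu:=\frac{\bar F^2}{4\pi jk}=f(w)+\nu^{-1}r(w,\nu^{-1/2}),
\end{equation}
where $r$ is a smooth function independent of $(j,k)$. The number
$T(\nu)=c(\bar G_\nu)$ has the two stated properties.

{\it The true solution.} Let $W'=\{w\in W\mid|\bar a|<\nu^{-3n}\}$. For large $\nu$,
this set is close to $K$ and does not meet $\pa W$. We claim that, on $W'$,
\begin{equation}\label{eq:div}
|\det(\bar A-\zeta)|\geq\nu^{-2n}\qquad\text{for }\zeta=e^{2\pi ip/j},\ 0<p<j.
\end{equation}
Otherwise (\ref{eq:det}) gives $|{\rm tr}\bar A-2\cos(2\pi p/j)|\leq2\nu^{-2n}$. Since
$2-2\cos(2\pi p/j)\geq16j^{-2}$, we get $\det(\bar A-1)\geq j^{-2}$. Newton's lemma
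then gives a fixed point $y=O(j^2\nu^{-3n})$ of $P_w(\cdot,\e_\nu)$. Its rotation number
is $\nu+O(\nu|y|)$ and its trace is ${\rm tr}\bar A+O(|y|)$. So the pair is resonant, a
contradiction.

Linearize the averaged equations at the averaged solution, and take the discrete Fourier
transform in $i$. A mode $\zeta\ne1$ gives the matrix $\bar\Pl_w'-\zeta$. Its entries
are $O(\nu^{3/2})$ and its determinant is $(1-\zeta)^2\det(\bar A-\zeta)$. The mode
$\zeta=1$ gives the map
\[ (\delta\e,\delta b,\delta e)\mapsto
 \big(\pa_\e P_w\,\delta\e-\delta b,\ \pa_\e(2\e^{-2}\tau_w)\,\delta\e,\ -\delta e\big),\]
and $\pa_\e(2\e^{-2}\tau_w)\sim-4f\e^{-3}$. As $j\leq\nu^m$, the inverse of the
linearization is bounded by a power of $\nu$ in the sup norm. The derivatives of the
equations are bounded in the same way.

We can thus apply the implicit function theorem, using (\ref{eq:flat}). For some fixed
$C$, the system (\ref{eq:shoot}) has a unique solution within $\nu^{-C}$ of the averaged
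one. It is smooth in $z\in E|_{W'}$, and it is $O(\nu^{-\infty})$-close to the averaged
solution in $C^1$. In particular, $F-\bar F=O(\nu^{-\infty})$ in $C^1$.

{\it Critical points of $F$.} The arcs of $X$ do not contribute to the first variation
of $F$. Let $s\mapsto\eta_i(s)$ denote the segments. Then $dF(\xi)=jB(\xi;b,e)$, where
$B$ is the bilinear form
\[ B(\xi;b',e')=\frac1j\sum_i\int_0^1
   d\lambda_{\eta_i(s)}\big(d\sigma_z(b',0,e'),\ \pa_\xi\eta_i(s)\big)\,ds . \]
Likewise $d\bar F(\xi)=j\bar B(\xi;\bar a,0)$. The norm of $\bar B$ is bounded by a
power of $\nu$, and $B-\bar B=O(\nu^{-\infty})$. We compute $\bar B$ from
\[ d\bar\lambda=\e^{-1}d\alpha_\e+\tfrac\e2d\vartheta
   +d\e\wedge\big(\pa_\e(\e^{-1}\alpha_\e)+\tfrac12\vartheta\big). \]
We have $d\e_\nu=O(\e_\nu)$, and $\alpha|_{\Delta_w}$ vanishes at the centre of the
disc. As in (\ref{eq:df}), we get, for $\xi\in T_wW$ lifted horizontally,
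\begin{equation}\label{eq:B}
\begin{split}
\bar B(Z;b',e')&=e'/2,\\
\e_\nu\bar B(\xi;b',0)&=d\alpha\big(b',\tfrac12(1+A)\xi_D\big)
   +O\big((|a|+\nu^{-1})|b'||\xi|\big).
\end{split}
\end{equation}
Near $K$ the matrix $1+A$ is invertible, and $\xi_D$ ranges over all of $D_w$. Suppose
that $dF(z)=0$. The first line of (\ref{eq:B}) gives $|e|\leq O(\nu^{-\infty})|b|$, and
the second gives $|b|\leq\nu^{C'}|e|$. So $(b,e)=0$. Thus $z$ is critical if and only if
the jump vanishes, and then $\gamma_z$ is a periodic geodesic.

{\it The minimax.} We have $|d\bar G_\nu|\geq c|\bar a|$ on $W$. Near $K$ this follows
from (\ref{eq:B}), and elsewhere from (\ref{eq:G}). Let $\chi$ be a cut-off equal to $1$
on $[0,\frac12]$ and supported in $[0,1)$. On $E|_W$, put
\[ G=\bar G_\nu+\chi(\nu^{3n}|\bar a|)\Big(\frac{F^2}{4\pi jk}-\bar G_\nu\Big). \]
Then $G-\bar G_\nu=O(\nu^{-\infty})$ in $C^1$. So $\bar a=O(\nu^{-\infty})$ at every
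critical point of $G$, and such a point is critical for $F$.

Let $\Cl_{j,k}$ be the compact set of the geodesics $\gamma_z$ with $dG(z)=0$. The
critical value $c(G)=T(\nu)+O(\nu^{-\infty})$ gives the required length. At a
corresponding point, $a(w)$ and $f(w)-T$ are $O(\nu^{-1})$. Moreover, the geodesic
follows the Reeb arc issued from $w$ up to $O(\nu^{-1/2})$. This proves 2.

{\it Openness.} Let $\gamma_z\in\Cl_{j,k}$. For $z'$ near $z$, read the $j$ successive
returns of the fixed curve $\gamma_z$ in the coordinates $\sigma_{z'}$, and consider the
map
\[ z'\mapsto\Big(\frac1j\sum y_i,\ \frac1j\sum\psi_i\Big). \]
It vanishes at $z$. Its derivative along $Z$ is $(0,-1)$. The derivative of its first
component along $\xi\in T_wW$ is $-\xi_D+O(\nu^{-1}|\xi|)$. So it is a submersion at
$z$.

For a periodic geodesic close enough to $\gamma_z$, the same map therefore vanishes at
some $z'$ near $z$. This geodesic then solves (\ref{eq:shoot}) with zero jump. By
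uniqueness it is $\gamma_{z'}$, and $dG(z')=0$.

{\it Proof of 1.} Cover $K$ by finitely many thin solid tori around orbits of $K$. We do
this so that, for each point near $K$, one of the tori contains all the loops $\ell_w$
passing near that point. In such a torus the loops $\ell_w$ have degree $1$, or degree
$q$ if the core is exceptional.

Trivialize $E$ over the torus so that the holonomy angle of these loops, computed in the
trivialization, is $\kappa$. The first homology of $E$ over the torus is then $\Z^2$. A
curve of $\Cl_{j,k}$ lying over the torus has class $(j,k)$, or $(qj,k)$ if the core is
exceptional. This class determines $(j,k)$, and a curve with primitive class is prime.
Time reversal changes the sign of $h$, so it identifies no two of our curves.

{\it Case I.} We fix $b=0$ and drop the condition $\sum y_i=0$. The map $P_w(\cdot,\e)$
has a smooth fixed point $y(\e)=O(\e^2)$. The averaged solution is $y_i=y(\e_\nu)$,
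where $\tau_w(y(\e_\nu),\e_\nu)=\pi\nu\e_\nu^2$. The bound (\ref{eq:div}) at this point
follows directly from non resonance. The mode $\zeta=1$ is invertible because $A-1$ is,
and $\pa_\e P_w=O(\e)$. Now $F$ is a function on the circle $E_w$, and its critical
points have $e=0$ by the first line of (\ref{eq:B}). We take $G=F^2/(4\pi jk)$, and the
rest is unchanged.
\end{demo}

\section{The resonant pairs}\label{sec:res}

In case I, if the multipliers are primitive $q$-th roots of unity, we call $j$ {\it
admissible} when $q$ does not divide $j$. In all other cases every $j$ is admissible.

\begin{prop}\label{prop:res}
The number of resonant pairs with $j\leq J$ admissible and $V\leq k/j\leq2V$ is
$o(J^2V)$ as $V\to\infty$, uniformly for $J\leq V^m$.
\end{prop}

\begin{demo}
The fixed points involved have $cV^{-1/2}\leq\e\leq CV^{-1/2}$, and their orbits tend to
$K$. Each of these orbits meets one of finitely many fixed discs $\Delta_w$, $w\in K$,
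at a point with $|y|\leq r_0/2$. We may thus work on one disc, and we drop $w$ from the
notation.

Let $t_0={\rm tr}A$ on $K$, so that $t_0=2$ in case II. The traces of our fixed points
are $t_0+O(V^{-1/2})$. This is clear in case I. In case II, a fixed point of
$P(\cdot,\e)$ satisfies $P(y,0)-y=O(\e^2)$. If $|\det(\pa_yP(y,0)-1)|/\e$ were large,
Newton's lemma would give a non degenerate fixed point of $P(\cdot,0)$, contradicting
(C2). So this determinant is $O(\e)$, and (\ref{eq:det}) gives the claim.

{\it Polynomial approximation.} Cover the fixed points by $n_V$ squares $Q$ of side
$V^{-1/16}$. We have $n_V=O(V^{1/8})$ in case II, and we can take $n_V=1$ in case I. On
each square, replace $P$, $\tau$ and ${\rm tr}\,\pa_yP$ by Taylor polynomials
$P^*,\tau^*,t^*$ in $(y,\e)$. A degree depending only on $m$ makes the errors smaller
than $V^{-2n}$.

Let $\Dl_Q$ be the set of the points $(\nu,t)$ with
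\[ V\leq\nu\leq2V,\qquad|t-t_0|\leq CV^{-1/2},\qquad t\leq2-16J^{-2}, \]
for which some $(y,\e)\in Q\times[cV^{-1/2},CV^{-1/2}]$ satisfies
\begin{equation}\label{eq:wit}
|P^*-y|\leq2V^{-n},\quad|t^*-t|\leq2V^{-n},\quad
|\tau^*/(\pi\e^2)-\nu|\leq2V^{-n}.
\end{equation}
Put $\Dl=\bigcup_Q\Dl_Q$. A resonant pair gives a point $(k/j,2\cos(2\pi p/j))$ of
$\Dl$.

All the sets $\Dl_Q$ belong to one semi-algebraic family. The number of connected
components is bounded in such a family \cite{BCR}. Hence every horizontal or vertical
slice of $\Dl$ is a union of $O(n_V)$ intervals.

{\it The area of $\Dl$.} At a point satisfying (\ref{eq:wit}), we have $P-y=O(V^{-n})$,
and $\det(\pa_yP-1)\geq J^{-2}$ by (\ref{eq:det}). This remains true when $\e$ is
rounded to a multiple of $V^{-n}$.

For each of these $O(V^n)$ multiples, cover the disc by $O(J^4)$ balls of radius
$cJ^{-2}$. By Newton's lemma, the points $y$ in question which lie in one ball form a
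set of diameter $O(J^2V^{-n})$. The corresponding points $(\nu,t)$ lie in a rectangle
with sides $O(V^{3/2}J^2V^{-n})$ and $O(J^2V^{-n})$. Therefore $\Dl$ has area
$O(J^8V^{3/2-n})$.

Call $\nu$ {\it bad} if the slice of $\Dl$ above $\nu$ has measure at least $J^{-4}$.
The bad values form a set of measure $O(J^{12}V^{3/2-n})=O(V^{-1/2})$.

{\it Counting.} For admissible $j\leq J$, let $I_j$ be the set of the $\nu$ such that
$(\nu,2\cos(2\pi p/j))\in\Dl$ for some $0<p<j$. It is a union of $O(jn_V)$ intervals.
The numbers $2\cos(2\pi p/j)$ which occur are different from $t_0$, and two distinct
ones differ by at least $16J^{-4}$.

Let $q_V$ be the least denominator of a rational $r$ with
$0<|2\cos2\pi r-t_0|\leq CV^{-1/2}$. We have $q_V\to\infty$ in case I, and
$q_V\geq cV^{1/4}$ in case II. In both cases $n_V/q_V\to0$.

If $\nu$ is not bad, its slice contains $O(n_V)$ of the numbers $2\cos(2\pi p/j)$. Each
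of them occurs for at most $J/q_V$ values of $j$. Hence
\[ \sum_j|I_j|=O(JV^{-1/2}+JVn_V/q_V)=o(JV). \]
The number of $k$ with $k/j\in I_j$ is at most $j|I_j|+O(jn_V)$. Summing over $j$ gives
the result.
\end{demo}

\section{The weights}\label{sec:weights}

Put $\delta_q=q^{-1}\prod_{p|q}\frac p{p+1}$, the product being over primes. Then
$\delta_1=1$, and $\delta_q\leq\min(1/3,1/q)$ for $q\geq2$. We define the following {\it
weights}:
\begin{itemize}
\item $1/T$ for a non degenerate orbit of period $T$ whose multipliers are not roots of
unity;
\item $(1-\delta_q)/T$ for an orbit of period $T$ whose multipliers are primitive $q$-th
roots of unity, $q\geq2$;
\item $q\delta_q/T$ for an essential block of level $T$, with $q$ as in (C1).
\end{itemize}

\begin{prop}\label{prop:weights}
Consider one of the following collections: finitely many non degenerate orbits; an
essential block; an essential block together with the exceptional orbit of its cluster.
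If $\varpi$ is the sum of their weights, then
\[ \liminf_{L\to\infty}\frac{N(L)}{L^2\log L}\geq\frac{3\varpi}{2\pi^3}. \]
\end{prop}

\begin{demo}
Consider first one orbit or one block, of weight $\varpi$. For large $x$, we count the
pairs with
\[ jk\leq x,\qquad k/j\geq x^{1/(2m+1)} . \]
They satisfy $j\leq Y:=x^{m/(2m+1)}\leq\nu^m$. We keep those for which $j$ is admissible
and $k$ is prime to $j$ (case I) or to $qj$ (case II).

Let $\varphi$ be Euler's function. An interval of length $s$ contains
$s\varphi(i)/i+O(i)$ integers prime to $i$. M\"obius inversion also gives
\[ \sum_{i\leq Y,\ q|i}\frac{\varphi(i)}{i^2}=\frac{6\delta_q}{\pi^2}\log Y+O(1). \]
For each of the three kinds of weight, the number of pairs kept is therefore
\[ \frac6{\pi^2}\,\varpi T\,\frac m{2m+1}\,x\log x+O(x). \]
We apply Proposition \ref{prop:res} on dyadic intervals $[V,2V]$, with $J=\sqrt{x/V}$.
It shows that $o(x\log x)$ of these pairs are resonant.

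For each of the other pairs, $\Cl_{j,k}$ is a union of families. One of these families
contains a geodesic with $l^2\leq4\pi Tx(1+o(1))$. We take $x=(1-o(1))L^2/(4\pi T)$, and
we let $L$ and then $m$ tend to infinity. This gives the bound.

It remains to see that the contributions add up. The geodesics attached to distinct non
degenerate orbits lie in disjoint solid tori. In a solid torus around an exceptional
orbit, the geodesics attached to the block have degree divisible by $q$, and those kept
for the orbit itself do not.
\end{demo}

\section{Construction of blocks}\label{sec:blocks}

\subsection{A transverse surface}

\begin{lemm}\label{lemm:u}
Let $K\ne M$ be a cluster. There is a smooth map $u$ from a neighbourhood of $K$ to
$\R/\Z$, with $du(R)>0$, which has degree $q$ on the loops $\ell_w$.
\end{lemm}
\begin{demo}
The circle $\R/\Z$ acts on $K$ by $s\cdot w=\phi_{sf(w)}(w)$. The action is free on the
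complement $K'$ of the exceptional orbit. Let $\Sigma$ and $\Sigma'$ be the orbit spaces
of $K$ and $K'$. We use \v Cech cohomology with integer coefficients.

Since $M$ is connected and $K\neq M$, we have $H^3_c(K')=H^3(K)=0$. Since $\Sigma'$
embeds locally in a plane, $H^4_c(\Sigma')=0$. The Gysin sequence
\[ H^3_c(K')\to H^2_c(\Sigma')\to H^4_c(\Sigma') \]
then gives $H^2(\Sigma)=H^2_c(\Sigma')=0$. So the principal circle bundle
$K/\Z_q\to\Sigma$ is trivial. This means that there is a continuous $u:K\to\R/\Z$ with
$u(s\cdot w)=u(w)+qs$.

Extend $u$ to a neighbourhood of $K$, approximate it uniformly by a smooth map, and
average the result along the flow over a unit time. The degree is unchanged. On $K$, the
derivative along $R$ is now close to $q/f$, and so it is positive.
\end{demo}

Put $S=u^{-1}(0)$, $K_0=K\cap S$ and $\omega=d\alpha|_S$. Let $\psi_t$ be the flow of
$R/du(R)$, and let $P=\psi_q|_S$. Using a metric on $S$, write
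\[ P(x)=\exp^S_xv(x),\qquad B=\nabla v . \]
If we identify $T_xS$ with $D_x$ along $R$, then $v=a+O(|a|^2)$ and $B=A-1+O(|a|)$.
Hence $B^2$ and ${\rm tr}B$ tend to $0$ as $x\to K_0$, and (\ref{eq:df}) becomes
\begin{equation}\label{eq:dfS}
df|_S=\omega\big((1-\tfrac12B)v,\cdot\big)+o(|v|).
\end{equation}
We shrink $S$ so that $K_0$ is both the fixed point set of $P$ and the critical set of
$f|_S$.

The set $f(K_0)$ is compact and has measure zero. So $K_0$ has arbitrarily small
neighbourhoods $S_1\subset S$ of the following kind: $S_1$ is a compact surface, and
$f|_{\pa S_1}$ is a Morse function with no critical value in $f(K_0)$.

Given such an $S_1$, cover $f(K_0)$ by the interiors of finitely many disjoint closed
intervals $I$ avoiding these critical values. Their total length can be taken
arbitrarily small. The components of the sets $S_1\cap f^{-1}(I)$ are blocks, and they
cover $K_0$.

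\begin{lemm}\label{lemm:index}
If the fixed point index of $P$ on $K_0$ is not zero, one of these blocks is essential.
\end{lemm}
\begin{demo}
By (\ref{eq:dfS}), this index is the total index of the gradient of $f|_S$. By Morse
theory, the latter is the sum of the Euler characteristics of the pairs $(W,\pa_-W)$.
\end{demo}

\subsection{Roots of unity}

The next lemma is the classical argument of \cite{SS}.

\begin{lemm}\label{lemm:SS}
Suppose that periodic orbits converge to an orbit $\Gamma$, and that their periods
converge to $s$ times the period of $\Gamma$, with $s\geq2$. Then $\Gamma$ is non
degenerate.
\end{lemm}
\begin{demo}
Let $\Pi$ be the Poincar\'e map of $\Gamma$ and let $A=\Pi'(0)$. There are points
$y\to0$ with $\Pi(y)\ne y$ and
\[ 0=\Pi^s(y)-y=(1+A+\dots+A^{s-1}+o(1))(\Pi(y)-y). \]
This is impossible if $A$ is unipotent.
\end{demo}

\begin{prop}\label{prop:root}
Let $\Gamma$ be an orbit of period $T$ whose multipliers are primitive $q$-th roots of
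unity, $q\geq2$. Assume that the sum of the inverse periods of all the other non
degenerate orbits is at most $3/(2qT)$. Then $\Gamma$ is the exceptional orbit of
clusters having essential blocks of levels arbitrarily close to $qT$.
\end{prop}
\begin{demo}
The other non degenerate orbits have periods at least $2qT/3$, and finitely many of them
have period below any given bound. Let $I\subset(qT-T/4,qT+T/4)$ be a small interval
around $qT$ whose ends are outside the spectrum. Let $K$ be the union of $\Gamma$ and of
the degenerate orbits with period in $I$. Let $f$ be $qT$ on $\Gamma$, and the period on
the other orbits.

Consider a convergent sequence of degenerate orbits of $K$, with convergent periods.
Either the limit is degenerate and its period is the limit of the periods, or, by Lemma
\ref{lemm:SS}, it is non degenerate with period at most $\frac12\sup I<2qT/3$. In the
second case the limit is $\Gamma$, and the periods tend to $qT$. So $K$ is compact, $f$
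is continuous, and (C1) and (C2) hold.

To prove (C3), let $\phi_{t_i}(w_i)=w_i$, with $w_i\notin K$ and
$(w_i,t_i)\to(w,f(w))$. Only finitely many orbits outside $K$ have their period in $I$.
So, along a subsequence, $t_i$ is $s$ times the period of $w_i$, with $s\geq2$. It
follows that $w\in\Gamma$ and that $s$ divides $q$. But the $(q/s)$-th iterate of
$\Gamma$ is non degenerate, so $w_i\in\Gamma$ for large $i$. This contradiction shows
that $K$ is a cluster.

If $K=M$, we are done. Otherwise we use the mod $p$ theorem (see \cite{Do}): if $p$ is
prime and $K_0$ is a compact isolated set of fixed points of $\Phi^p$ which is invariant
under $\Phi$, then the indices of $\Phi^p$ and of $\Phi$ on $K_0$ are congruent modulo
$p$.

Take a prime $p$ dividing $q$, and $\Phi=\psi_{q/p}|_S$. The only fixed point of $\Phi$
in $K_0$ is the point $\Gamma\cap S$, and it is non degenerate. So the index of $P$ is
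$\pm1$ modulo $p$. Lemma \ref{lemm:index} gives an essential block, whose level lies in
$I$.
\end{demo}

\section{Removing degenerate orbits}\label{sec:remove}

\begin{prop}\label{prop:remove}
Let $T_1>T_*$ be outside the spectrum, and assume that all orbits of period less than
$T_1$ are degenerate. Then their union $K$ is a cluster with $q=1$, and it has an
essential block.
\end{prop}

The set $K$ is non empty by (\ref{eq:Tstar}), and it is a cluster by Lemma
\ref{lemm:SS}. Suppose that it has no essential block; in particular $K\ne M$. For each
small $\delta>0$, we will construct a contact form diffeomorphic to $h\alpha$, with
$\max h\leq1+o(1)$ as $\delta\to0$, and without orbits of period $\leq T_1$. This gives
$T_*\geq T_1$, a contradiction.

We keep the notation $S,K_0,\omega,P,v,B$. We use Gray's theorem in the following form.
For a path of contact forms $\alpha^s$, $0\leq s\leq1$, with Reeb fields $R^s$, there is
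an isotopy which pulls $\alpha^1$ back to $h\alpha^0$, with
$|\log h|\leq\sup|\dot\alpha^s(R^s)|$. It is stationary where the path is constant.

\subsection{A chart near $K$}

Let $\rho:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Put
$P_t(x)=\exp_x^S(\rho(t)v(x))$. This map fixes $K_0$, where its derivative $1+\rho B$ is
unipotent. So $(x,t)\mapsto\psi_t(P_t^{-1}x)$ identifies a neighbourhood of
$K_0\times\R/\Z$ in $S\times\R/\Z$ with a neighbourhood of $K$.

In this chart the Reeb orbits are the curves $(P_t(x),t)$. They are tangent to
$\pa_t+Y_t$, where
\begin{equation}\label{eq:Y}
Y_t=\dot\rho\,(1-\rho B)v+o(|v|).
\end{equation}
Write $\alpha=H_tdt+\beta_t$, and let $d_S$ be the differential along $S$. Then
\[ \omega_t:=d_S\beta_t=(P_t^{-1})^*\omega=\omega+o(1),\qquad
   \dot\beta_t-d_SH_t+\iota_{Y_t}\omega_t=0 . \]

Let $f_1=\int_0^1H_tdt$. We claim that
\begin{equation}\label{eq:f1}
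f_1-f=O(|v|^2).
\end{equation}
Close the Reeb arc from $x$ to $P(x)$ by a segment of $S$. The integral of $\alpha$ on
this loop differs from $f(x)$ by the integral of $d\alpha$ on a triangle of size
$O(|v|)$. It differs from $f_1(x)$ by the integral of $d\alpha$ on the surface
$(s,t)\mapsto(\exp^S_x(s\rho(t)v),t)$. On this surface the $s$-derivative is $O(|v|)$,
and the $t$-derivative is within $O(|v|)$ of $\ker d\alpha$. Both differences are thus
$O(|v|^2)$.

Put $\Theta=\int_0^t(H_s-f_1)ds$. The forms $\alpha-s\,d\Theta$, $0\leq s\leq1$, are
contact forms near $K$, and their Reeb fields $R^s$ are parallel to $R$. The flow of
$\Theta R^s$ preserves $K$ and pulls these forms back to $\alpha$. After this change of
chart, we may assume that
\[ \alpha=f_1dt+\beta_0+\eta_t,\qquad
   \eta_t=\int_0^t(df_1-\iota_{Y_s}\omega_s)\,ds . \]
Since $\eta_1=0$, we have $df_1=O(|v|)$. So $\eta_t$ and $\dot\eta_t$ are $O(|v|)$.
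Moreover $d_S\eta_t=\omega_t-\omega=o(1)$.

\subsection{Making the form invariant}

From now on, $o(1)$ refers to $\delta\to0$, on the region $\{|v|\leq\sqrt\delta\}$.
Choose $\chi:S\to[0,1]$, a function of $\log|v|$, equal to $1$ for $|v|\geq\delta$ and
to $0$ for $|v|\leq\delta e^{-1/\delta}$, with $|v||d\chi|\leq C\delta$. Put
\[ f'=f+\chi(f_1-f),\qquad \alpha'=f'dt+\beta_0+\chi\eta_t, \]
and extend $\alpha'$ by $\alpha$ to $M$. Both $\alpha'-\alpha$ and $d\alpha'-d\alpha$
are $o(1)$. By Gray's theorem, $\alpha'$ is a contact form diffeomorphic to
$(1+o(1))\alpha$.

\begin{lemm}\label{lemm:nonew}
For small $\delta$, the Reeb orbits of $\alpha'$ of period $\leq T_1$ lie in $K$.
\end{lemm}
\begin{demo}
The kernel of $d\alpha'$ is spanned by $\pa_t+Y'_t$, where
\[ \iota_{Y'_t}(\omega+o(1))=df'-\chi\dot\eta_t
   =(1-\chi)df+\chi\,\iota_{Y_t}\omega_t+(f_1-f)d\chi . \]
By (\ref{eq:dfS}), (\ref{eq:Y}) and (\ref{eq:f1}),
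\[ Y'_t=(p-p_1B)v+o(|v|),\qquad p=1-\chi+\chi\dot\rho , \]
where $p_1$ is a bounded function.

It is enough to consider an orbit $x(t)$ through a point $x_0$ with
$0<|v(x_0)|\leq\delta$. Suppose that it closes after $s$ turns. The integer $s$ is
bounded in terms of $T_1$. Put $v_0=v(x_0)$. By Gronwall's lemma, $|v(x(t))|$ stays
comparable to $|v_0|$, and $\xi=x(t)-x_0$ is $O(|v_0|)$ in a local chart. So $\chi$
varies by $o(1)$ along the orbit, and $\int p\,dt=s+o(1)$.

Freeze $B$ at $x_0$. Since $v(x(t))=v_0+B\xi+o(|v_0|)$ and $B^2=o(1)$, we have
\[ \dot\xi=p\,v_0+p\,B\xi-p_1Bv_0+o(|v_0|),\qquad B\dot\xi=p\,Bv_0+o(|v_0|). \]
Integrating the second equation over the period gives $Bv_0=o(|v_0|)$. Integrating it up
to time $t$ then gives $B\xi=o(|v_0|)$. The first equation now yields $sv_0=o(|v_0|)$,
which is absurd.
\end{demo}

\subsection{Removing the critical points}

Let $S_2$ be an open neighbourhood of $K_0$ on which $\chi=0$. Over $S_2$ we have
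\[ \alpha'=f\,(dt+\beta),\qquad \beta=\beta_0/f, \]
and $\Omega=d\beta$ is an area form. The Reeb field of a form of this type projects to
the field $Y$ defined by $\iota_Y\Omega=df/f^2$. It vanishes on $K_0$.

Choose $S_1\subset S_2$ as in Section \ref{sec:blocks}, so small that:
\begin{itemize}
\item[(a)] each trajectory of $Y$ of duration $2T_1$ starting in $S_1$ lies in a disc
contained in $S_2$;
\item[(b)] on each component of $S_1$, we have $\max f\leq(1+\delta)\min f$.
\end{itemize}
Condition (b) can be met because $f(K_0)$ is nowhere dense. Then choose intervals $I$ of
small total length, and consider the corresponding blocks $W$.

{\it The new function.} By assumption, $H_*(W,\pa_-W;\Z_2)=0$. Since $W$ is connected
and orientable, there are two possibilities. Either $\pa_-W$ is an arc and $W$ is a
rectangle, or $\pa_-W$ is a circle and $W$ is an annulus. In both cases there is a
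diffeomorphism $W\to[c_-,c_+]\times\pa_-W$ whose first component equals $f$ near
$\pa W$. Replace $f$ by this component on each block. We get a function $\tilde f$
without critical points on $S_2$, whose level sets in each block are connected.

The number of blocks above one interval $I$ is bounded independently of the choice of the
intervals. Indeed, each monotone arc of $f|_{\pa S_1}$ contains at most one side above
$I$, and this bounds the number of rectangles. In the annuli, take the circles of one
level of $\tilde f$. They are independent in $H_1(S_1;\Z_2)$, because a region bounded
by some of them would contain a critical point of $\tilde f$. This bounds the number of
annuli.

{\it The new area form.} For each block, take a thin box in the interior of $S_1$, with
coordinates $(\tilde f,s)$, which is crossed by all the level curves of the block. For
an area form $\mu\,|d\tilde f\wedge ds|$, the time needed to cross the box is
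$\tilde f^2\int\mu\,ds$. So there is a non negative $2$-form $\Omega_W$, supported in
the box and of mass at most $C(c_+-c_-)$, which adds more than $T_1$ to the crossing
time of each of these curves. Here $C$ depends only on $T_1$ and $\min f$.

The total mass of the forms $\Omega_W$ tends to $0$ with the total length of the
intervals. We can thus choose a form $\Omega'$, with $0\leq\Omega'\leq\Omega/2$ and
compact support in the interior of $S_1$, which has the same mass as $\sum\Omega_W$ on
each component of $S_1$. Then $\sum\Omega_W-\Omega'=d\beta'$, where $\beta'$ has compact
support in the interior of $S_1$. Put
\[ \tilde\alpha=\tilde f\,(dt+\beta+\beta') \]
over $S_1$, and $\tilde\alpha=\alpha'$ elsewhere.

The contact forms $dt+\beta+s\beta'$ all have the Reeb field $\pa_t$, and
$\beta'(\pa_t)=0$. Their Gray isotopy therefore has conformal factor $1$. It preserves
each component of $S_1\times\R/\Z$. By (b), $\tilde\alpha$ is diffeomorphic to
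$h\alpha'$ with $h\leq1+\delta$.

{\it Conclusion.} Suppose that $\tilde\alpha$ has an orbit of period $\leq T_1$. By
Lemma \ref{lemm:nonew} it passes over $S_1$, and by (a) it stays over $S_2$. It projects
to a closed level curve of $\tilde f$, which is described in a time at most $T_1$.

This curve meets no block, for it would then cross a box. So it is a periodic orbit of
$Y$. Since $\Omega+d\beta'\geq\Omega/2$, its period for $Y$ is at most $2T_1$. By (a) it
bounds a disc in $S_2$, and $\tilde f$ has a critical point in this disc. This is
impossible, and Proposition \ref{prop:remove} is proved. \hfill$\square$

\section{End of the proofs}\label{sec:end}

Fix $T_1>T_*$. After decreasing it, we may assume that it is outside the spectrum. By
Proposition \ref{prop:remove}, there is either a non degenerate orbit of period $T<T_1$,
or an essential block of level $T<T_1$ in a cluster with $q=1$.

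Proposition \ref{prop:exist} with $j=1$ gives part 1 of Theorem \ref{theo:seq}. It also
gives $l_{k+1}^2-l_k^2\to4\pi T$. So the lengths $l_k$ are eventually distinct, and
$\liminf\Lambda(L)/L^2\geq1/(4\pi T_1)$.

In part 2 of Theorem \ref{theo:seq}, either $\Gamma$ is non degenerate, or it is a
cluster. In the second case Lemma \ref{lemm:index} gives an essential block, of level
$T_0$. Proposition \ref{prop:exist} applies in both cases.

We turn to $N(L)$, and apply Proposition \ref{prop:weights}. A block with $q=1$ has
weight $1/T$. So does a non degenerate orbit whose multipliers are not roots of unity.
There remains the case of an orbit $\Gamma$ whose multipliers are primitive $q$-th roots
of unity, $q\geq2$.
\begin{itemize}
\item Suppose that the assumption of Proposition \ref{prop:root} fails. Then finitely
many other non degenerate orbits have total weight at least
$\frac23\cdot\frac3{2qT}\geq\delta_q/T$. With $\Gamma$, the total weight is at least
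$1/T$.
\item Suppose that it holds. Then $\Gamma$ and a block of level $T'$ have total weight
$(1-\delta_q)/T+q\delta_q/T'$. This tends to $1/T$ as $T'\to qT$.
\end{itemize}
In all cases, $\liminf N(L)/(L^2\log L)\geq3/(2\pi^3T_1)$. Letting $T_1$ decrease to
$T_*$ gives the two inequalities of Theorem \ref{theo:count}.

\section{Two examples}\label{sec:ex}

\subsection{The sphere}

Let $D$ be the complex tangent bundle of the unit sphere of $\mathbb{C}^2$, with the
round metric. Then $\alpha=\frac12\sum(x_idy_i-y_idx_i)$, and all Reeb orbits have
period $\pi$. By (\ref{eq:Tstar}), $T_*=\pi$.

The co-metric is the difference of the round co-metric and of the square of the Hopf
momentum, and these two functions commute. So the geodesic with initial point $z$, unit
initial velocity $v\in D_z$ and Hopf momentum $s$ is
\[ t\mapsto e^{-ist}\Big(\cos(\rho t)\,z+\frac{\sin(\rho t)}\rho\,(v+isz)\Big),
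   \qquad\rho=\sqrt{1+s^2}. \]
It has the form $e^{i(\rho-s)t}z_++e^{-i(\rho+s)t}z_-$, with $z_\pm$ non zero and
orthogonal.

Since $(\rho-s)(\rho+s)=1$, this curve is periodic if and only if $(\rho-s)^2=j/k$ for
some coprime positive integers $j,k$. Its length is then $2\pi\sqrt{jk}$. The group
$U(2)$ is connected and acts transitively on the pairs $(z,v)$, and time reversal
exchanges $j$ and $k$. So there is exactly one family for each coprime pair $j\leq k$.
With $x=L^2/(4\pi^2)$, we get
\[ \Lambda(L)=\lfloor x\rfloor,\qquad
   N(L)\sim\frac3{\pi^2}\,x\log x\sim\frac3{2\pi^4}\,L^2\log L . \]
This completes the proof of Theorem \ref{theo:count}.

\subsection{An orbit which attracts no periodic geodesic}

On a small disc of $\R^2$, let $b=x^3+xy^2$, and let $\beta$ satisfy
$d\beta=(1+b)^{-1}dx\wedge dy$. On the product of the disc with $\R/\Z$, take
\[ D=\ker(dt+\beta),\qquad g=dx^2+dy^2 . \]
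Then $\alpha=(1+b)(dt+\beta)$. Along the Reeb flow, $\dot y=-(3x^2+y^2)/(1+b)$. So the
central circle is the only periodic Reeb orbit.

The momentum $p_t$ is a first integral of the geodesic flow, and the geodesics project
to plane curves of curvature $\pm p_t/(1+b)$. Suppose that one of these curves is closed
and lies in the disc of radius $\delta$. Then $p_t\ne0$. We reverse time if necessary,
parametrize the curve by its tangent angle $\theta$, and put $r=1/|p_t|$:
\[ (x',y')=r(1+b)(\cos\theta,\sin\theta). \]
The width of the curve shows that $r\leq2\delta$. The point
$(X,Y)=(x-r\sin\theta,\ y+r\cos\theta)$ satisfies
\[ (X',Y')=rb\,(\cos\theta,\sin\theta). \]

Let $(X_0,Y_0)$ be its position at the start of a turn, and let $s=r+|(X_0,Y_0)|$.
During the turn it moves by $O(rs^3)$. By the divergence theorem, the increment of $Y$
over the turn is
\[ \iint_{|(x,y)-(X_0,Y_0)|\leq r}(3x^2+y^2)\,dx\,dy+O(r^2s^5)
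   \geq cr^2s^2-Cr^2s^5 . \]
This is positive if $\delta$ is small, so the curve cannot be closed.

By the neighbourhood theorem for transverse knots, a neighbourhood of the central circle
embeds in any $(M,D)$. Extending the metric proves part 3 of Theorem \ref{theo:seq}.

\appendix
\section{Proof of the normal form}

Here $O(\e^k)$ means $\e^k$ times a tensor whose coefficients are smooth up to $\e=0$,
in a frame made of $\e\pa_\e$ and of vector fields on $E$. The operator $d$ preserves
these orders. The Lie derivative along a field $O(\e^k)$ raises them by $k$. We write
$\langle\cdot\rangle$ for the mean under rotations. On tensors of mean zero, $\Ll_Z$ has
an inverse, which preserves the orders and commutes with $d$.

{\it The first terms.} At $v\in E$, put $\mu_1=g(v,(\cdot)_D)$ and
$\mu_2=g(iv,(\cdot)_D)$. Then
\[ \lambda=\e^{-1}\alpha+\mu_1,\qquad d\alpha=\mu_1\wedge\mu_2,\qquad
   \Ll_Z\mu_1=-\mu_2 . \]
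Let $Y$ be the horizontal lift of $iv$. We have $\lambda(Y)=0$ and
$\Ll_Y\alpha=-\mu_1$. The form $\vartheta_1=\Ll_Y\mu_1$ satisfies $\vartheta_1(Z)=1$.
The pull-back of $\lambda$ by the time one map of $\e Y$ is
\[ \lambda_1=\e^{-1}\alpha+\frac\e2\vartheta_1+\frac{\e^2}3\Ll_Y\vartheta_1+O(\e^3). \]
The half-turn $v\mapsto-v$ changes the sign of $\Ll_Y\vartheta_1$. Hence
$\langle\lambda_1\rangle(Z)=\e/2+O(\e^3)$. Moreover,
\[ \e\,d\lambda_1=d\alpha-\frac{d\e}\e\wedge\alpha+O(\e^2). \]
So the kernel of $d\lambda_1$ is spanned by a field $X_1=Z+O(\e^2)$.

{\it Averaging.} We look for a field $\xi\sim\sum_{k\geq2}\e^k\xi_k$ whose time one map
pulls $X_1$ back to a field $X_2=\langle X_2\rangle+O(\e^\infty)$. The term $\e^k\xi_k$
adds $-\Ll_Z\xi_k$ to the coefficient of $\e^k$ in $X_2$, and does not change the lower
coefficients. So the $\xi_k$ can be chosen inductively, and Borel's lemma provides
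$\xi$.

Let $\lambda_2$ be the pull-back of $\lambda_1$, and let
$\lambda'=\lambda_2-\langle\lambda_2\rangle$. From $\Ll_{X_2}d\lambda_2=0$ we get
\[ \Ll_Zd\lambda'=-\Ll_{\langle X_2\rangle-Z}\,d\lambda'+O(\e^\infty). \]
Each use of this identity gains two orders, so $d\lambda'=O(\e^\infty)$. Cartan's
formula then gives $\lambda'=d\,\Ll_Z^{-1}(\lambda'(Z))+O(\e^\infty)$. We may therefore
replace $\lambda_2$ by its mean.

{\it The invariant part.} We have $\lambda_2=\lambda_1+\Ll_\xi\lambda_1+O(\e^3)$, with
$\Ll_\xi\lambda_1=O(\e)$. In the identity
\[ (\Ll_\xi\lambda_1)(Z)=Z(\lambda_1(\xi))+d\lambda_1(\xi,Z), \]
the first term has mean zero and the second is $O(\e^3)$. Hence
\[ \langle\lambda_2\rangle=\e^{-1}\alpha+O(\e),\qquad
   \langle\lambda_2\rangle(Z)=\e/2+O(\e^3). \]
We take the invariant function $2\langle\lambda_2\rangle(Z)$ as the new variable $\e$.
Then $\langle\lambda_2\rangle-\frac\e2\vartheta$ is invariant and vanishes on $Z$. It is
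thus of the form $\e^{-1}\alpha+\e\mu_\e+b\,d\e$, where $\mu_\e$ is a smooth family of
$1$-forms on $M$ and $b$ is smooth on $M\times[0,\e_0)$. Subtracting the differential of
$\int_0^\e b$ removes the last term, and changes $\mu_\e$ by a smooth family. This
proves Proposition \ref{prop:nf}. \hfill$\square$

\end{document}
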